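# Subcritical bifurcation and a global branch of traveling waves in plane Poiseuille flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** Li, Wang and Zhang proved that traveling waves bifurcate locally from plane Poiseuille flow at the upper neutral viscosity $\nu_+\sim\alpha^{11}$, for each small wavenumber $\alpha$. We show that this bifurcation is subcritical and compute the asymptotics of its Landau coefficient. We then continue the branch to zero viscosity: it contains a nontrivial traveling wave for every $0<\nu<\nu_+$. For $\nu\ll\nu_+$ these waves have amplitude of exact order $\alpha\nu^{1/3}$, and we determine the constant. The proof rests on a priori estimates in streamline coordinates that hold uniformly for viscous and for strongly nonlinear critical layers. No numerical information is used.

## 1. Introduction

We consider the Navier–Stokes system in the channel $(x_1,y)\in\mathbb R\times[0,2]$,
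$$\partial_t\mathbf u+\mathbf u\cdot\nabla\mathbf u-\nu\Delta\mathbf u+\nabla p=2\nu\mathbf e_1,\qquad \nabla\cdot\mathbf u=0,\qquad \mathbf u|_{y=0,2}=0.\tag{1.1}$$
Plane Poiseuille flow is the solution $(U,0)$ with $U=y(2-y)$. We seek traveling waves with periodic pressure,
$$\mathbf u=(U+\phi_y,-\alpha\phi_x)(x,y),\qquad x=\alpha(x_1-ct)\in\mathbb T=\mathbb R/2\pi\mathbb Z .$$
From now on
$$\varepsilon=\nu/\alpha,\qquad \nabla=(\alpha\partial_x,\partial_y),\qquad \Delta=\alpha^2\partial_x^2+\partial_y^2,\qquad J(f,g)=f_yg_x-f_xg_y,$$
and $\langle\cdot\rangle$ is the mean in $x$. Put $\Psi_p=\int_1^y(U-c)$ and $\Psi=\Psi_p+\phi$. The vorticity equation is
$$J(\Psi,w)+2\phi_x=\varepsilon\Delta w,\qquad w=\Delta\phi .\tag{1.2}$$
We impose
$$\nabla\phi=0\ \text{ and }\ \langle w_y\rangle=0\ \text{ on the walls},\qquad \phi(x+\pi,2-y)=-\phi(x,y).\tag{1.3}$$
The condition on $\langle w_y\rangle$ makes the pressure periodic. The last condition is the symmetry of the Tollmien–Schlichting (T–S) mode.

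For $\phi_k=\langle\phi e^{-ikx}\rangle$, $k\neq0$, the linearization of (1.2) is the Orr–Sommerfeld equation
$$T_k\Delta_k\phi_k+2\phi_k=0,\qquad \Delta_k=\partial_y^2-\alpha^2k^2,\qquad T_k=U-c+\frac{i\varepsilon}{k}\Delta_k .\tag{1.4}$$
By (1.3), $\phi_k$ is even about $y=1$ for odd $k$, and odd for even $k$.

### 1.1. Background

The two branches of the neutral curve of (1.4) were found formally by Heisenberg and Lin [Lin]. Grenier–Guo–Nguyen [GGN] constructed unstable modes between them, and Almog–Helffer [AH] proved stability of the even modes outside this range. Neutral modes for boundary layers were constructed by Chen–Wu–Zhang [CWZ].

The closest earlier work is that of Li–Wang–Zhang [LWZ]. For small $\alpha$ they obtained neutral viscosities $\nu_-\sim\alpha^7$ and $\nu_+\sim\alpha^{11}$, and proved simplicity and transversality there. The theory of Joseph–Sattinger [JS] and Iooss [Io] then gives traveling waves in an unquantified neighborhood of each neutral point. This leaves two questions.

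The first is the direction of the bifurcation. Computations by Chen–Joseph [CJ] and Bian–Dai–Grenier [BDG] indicate that it is subcritical on the upper branch, and [BDG] points out that no theoretical argument for the sign is available.

The second is how far the branch extends. The formal theory of nonlinear critical layers, due to Benney–Bergeron [BB], Davis [Da], Haberman [Ha] and Smith–Bodonyi [SB], predicts waves of amplitude $\nu^{1/3}$ far beyond the neutral curve. Deguchi–Walton [DW] compared such predictions with computations for Poiseuille flow. We know of no earlier proof that these waves exist.

We answer both questions for the upper branch.

### 1.2. Main results

The amplitude of a wave is
$$s=\frac34\int_0^2\phi_1\,dy,$$
so that $2sU\cos x$ has amplitude $s$. A translation in $x$ makes $s\ge0$. As $\alpha\to0$, the upper neutral point and the T–S eigenvalue $c(\nu)$ through it satisfy
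$$c_+\simeq\frac4{15}\alpha^2,\qquad \nu_+\simeq\frac{\pi^2}{8}\Big(\frac4{15}\Big)^5\alpha^{11},\qquad \nu_+\,c'(\nu_+)\simeq(1+i)\frac\pi4c_+^2,\tag{1.5}$$
where $\simeq$ means that the ratio tends to $1$. The T–S mode is therefore damped for $\nu$ slightly below $\nu_+$. These linear facts are essentially contained in [Lin, LWZ]. We derive them again because we need the profiles of the eigenfunction and its adjoint.

**Theorem 1.1.** *For small $\alpha$, an analytic curve $(\phi_s,c_s,\nu_s)$ of solutions of (1.2)–(1.3) bifurcates from $(0,c_+,\nu_+)$, and*
$$\nu_s=\nu_+\big(1-\mathsf Ls^2+O(s^4)\big),\qquad \mathsf L\simeq\Gamma\Big(\frac43\Big)\Big(\frac32\Big)^{1/3}\Big(\frac4\pi\Big)^{8/3}c_+^{-14/3}.$$
*In particular $\mathsf L>0$, and the bifurcation is subcritical.*

**Theorem 1.2.** *There are $\alpha_0,C>0$ such that for $0<\alpha\le\alpha_0$ the part $s>0$ of this curve extends to a connected set $\mathcal C$ of traveling waves with $s>0$. For **every** $0<\nu<\nu_+$, the set $\mathcal C$ contains a wave with viscosity $\nu$. All waves in $\mathcal C$ satisfy*
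$$\nu\le C\alpha^{11},\qquad s\le C\alpha\nu^{1/3},\qquad \|w\|_{L^2}\le C\alpha^{3/4}\nu^{1/12}.$$
*Moreover, uniformly on $\mathcal C$ as $\alpha\to0$,*
$$c\simeq\tfrac4{15}\alpha^2,\qquad \|\nabla(\phi-\langle\phi\rangle-2sU\cos x)\|_{L^2}=o(s).$$

The amplitude bound is sharp. Define
$$n(p)=\big\langle\sqrt{p-\cos x}\,\big\rangle,\qquad C_*=\lim_{R\to\infty}\Big(2n(R)-\int_1^R\frac{dp}{n(p)}\Big)>0 .$$

**Theorem 1.3.** *Every wave in $\mathcal C$ with $\nu\le\nu_+/C$ has $s\ge\alpha\nu^{1/3}/C$. If $\alpha\to0$ and $\nu/\nu_+\to0$, at arbitrary relative rates, then*
$$\frac{s}{\alpha\nu^{1/3}}\longrightarrow\Big(\frac{2C_*}{15}\Big)^{2/3}.$$

**Remark 1.4.** Fix a long period $2\pi/\alpha$. At every sufficiently large Reynolds number, Poiseuille flow then fails to attract some solution at $H^1$-distance $O(\nu^{1/12})$. For comparison, [CLSZ] proves decay of smooth perturbations of size $\nu^{2/3}$ in a periodic channel.

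**Remark 1.5.** The constants in Theorems 1.1 and 1.3 correspond to the two formal limits of Haberman's phase shift. We do not prove that $\mathcal C$ is a graph over $\nu$, and we make no claim about the waves that bifurcate from $\nu_-$.

### 1.3. Notations

The measure on $\mathbb T$ is normalized. We write $\|f\|$ for the $L^2$ norm on the channel and $\|f\|_y$ for the $L^2_x$ norm at height $y$. Sobolev norms on the channel use the scaled gradient $\nabla$. We set
$$f_{\ne}=f-\langle f\rangle,\quad \psi=\phi_{\ne},\quad d=\min(y,2-y),\quad \delta=(\varepsilon/c)^{1/2},\quad \mu=e^{-i\pi/4}/\delta .$$
The maximal function in $y$ is $\mathcal M$, and $\beta$ denotes a cutoff. The symbol $o(\cdot)$ refers to $\alpha\to0$, uniformly in all other data. We write $f\lesssim g$ for $f\le Cg$, and $f\lessapprox g$ for $f\le C|\ln\alpha|^Cg$. Neither symbol hides a factor $|\ln\nu|$. By (1.3), it suffices to argue near the lower wall and the lower critical layer.

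## 2. Main ideas and sketch of proof

### 2.1. The direction of bifurcation

At $\nu_+$ the critical layer has width $c^{5/3}$ and lies at distance about $c/2$ from the wall. It dominates the Landau coefficient. The leading contribution of the second harmonic vanishes because two Fourier transforms are supported on the same half-line. The contribution of the mean flow is the integral of a square.

### 2.2. The global branch

We split the vorticity as $w=w^o+w^b$, where $w^o$ satisfies a Neumann condition and $w^b$ is a wall layer of width $\delta$. This is a nonlinear version of a splitting used in [CLWZ]. The wall layer and the critical layer are linked by the exact identity
$$\varepsilon\|\nabla w^o\|^2=2\int\phi_xw^b ,$$
which replaces the formal balance of phase shifts in [Ha, SB].

The right side is of size $\delta s^2$. A variational principle, of the kind used for convection-enhanced diffusion [FP], bounds $\|\nabla w^o\|^2$ by the width $(cs)^{1/2}$ of the cat's eye. Hence $s\lesssim\alpha\nu^{1/3}$, and the flow inside the cat's eye need not be resolved. These estimates confine the branch to a region which it can leave only through $\nu=0$.

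### 2.3. Organization of the paper

Section 3 constructs the neutral mode. Section 4 states the a priori estimate and introduces streamline coordinates. Sections 5 and 6 treat the wall layer and the outer flow. Section 7 derives the nonlinear dispersion relation and completes the a priori estimate. Section 8 proves the theorems.

## 3. The Airy equation and the neutral mode

Fix $K\ge10^4$. In this section $k\in\{1,2\}$, constants may depend on $K$, and
$$(c,\varepsilon)\in\mathcal R=[\alpha^2/5,\alpha^2/3]\times[K^{-1}\alpha^{10},K\alpha^{10}].$$
Thus $\delta\sim c^2$ and $\kappa:=(\varepsilon/2)^{1/3}\sim c^{5/3}$. For a small absolute $\gamma>0$, put
$$\varrho=|U-c|+\kappa,\qquad q=1+\frac c\varrho,\qquad m=\Big(\frac\varrho\varepsilon\Big)^{1/2},\qquad \mathsf e=\exp\Big(-\gamma\int_0^dm\Big).$$
Then $d\lesssim q\varrho$ and $\|q-1\|_{L^2}\to0$. For $d\le c/4$ we have $m\sim1/\delta$. For $d\ge c/4$, the weight $\mathsf e$ is smaller than every power of $c$.

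Let $U(y_0)=c$ with $y_0<1$. In the variable $z=(y-y_0)/\kappa$, the operator $T_k/(2\kappa)$ converges to $z+\frac ik\partial_z^2$.

### 3.1. Pointwise estimates

**Lemma 3.1.** *Let $g=\varrho^{a_1}q^{a_2}\mathsf e^{a_3}$ with $|a_1|,|a_2|\le2$ and $0\le a_3\le3$. Suppose that $|T_ku|\le g$ and that $u$ satisfies homogeneous Dirichlet or Neumann conditions. Then $|u|+|u'|/m\lesssim g/\varrho$.*

*Proof.* If the bound on $u$ fails, there is a sequence $\alpha\to0$ with $\max\varrho|u|/g=1$, attained at $y_*$, and $T_ku=o(g)$. Rescale around $y_*$ by the length $1/m(y_*)$, divide by $u(y_*)$, and pass to a nonzero limit.

Suppose $\varrho(y_*)/\kappa\to\infty$. The limit solves $\frac iku''\pm u=0$ on the line, or on a half-line with the boundary condition, and is $O(e^{3\gamma|z|})$. For small $\gamma$ it vanishes.

Otherwise, after an affine change of variable, the limit solves $\frac iku''+zu=0$ on $\mathbb R$ and is $O(e^{C\gamma|z|^{3/2}})$. It is then the decaying Airy solution at both ends. Multiplying by $\bar u$ and taking imaginary parts gives $u=0$.

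Both cases are contradictions. The bound on $u'$ follows from the equation by interpolation on intervals of length $1/m$. ∎

Let $T_k^{-1}$ be the Neumann inverse, and put $\mu_k=\sqrt k\,\mu$. Let $h_k$ be the solution of $T_kh_k=0$ with the parity of $\phi_k$ and $h_k'(0)=-\mu_k^2$. The function $\mu_ke^{-\mu_ky}$, cut off at $y\sim c/4$, solves this equation up to $O(\mathsf e^3)$. Lemma 3.1 gives
$$|h_k-\mu_ke^{-\mu_ky}|\lesssim c^{-1}\mathsf e^2\quad(y\le c/8),\qquad |h_k|+\delta|h_k'|\lesssim\delta^{-1}\mathsf e^2 .\tag{3.1}$$

Within the same parity class, consider the following problem for $(\varphi,b,\Lambda)$:
$$\Delta_k\varphi=f+\Lambda-2T_k^{-1}\varphi+bh_k,\qquad \varphi=\varphi'=0\ \text{on the walls},\qquad \tfrac34\!\int\varphi=s .\tag{3.2}$$
For $k=2$ we set $\Lambda=s=0$. When $\Lambda=0$, the differential equation holds for some $b$ exactly when $T_k\Delta_k\varphi+2\varphi=T_kf$.

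**Lemma 3.2.** *Problem (3.2) has a unique solution, and*
$$|\Lambda|+|b|+\|\varphi'\|_\infty\lesssim|s|+\|f\|_{L^1}.$$
*If $k=s=1$ and $f=0$, then $\Lambda\to0$, $b\to2$, and $\varphi'=U'-2e^{-\mu y}+o(1)$ uniformly on $[0,1]$.*

*Proof.* Take a sequence $\alpha\to0$ along which $|\Lambda|+|b|+\|\varphi'\|_\infty$ is bounded and $\|f\|_{L^1}\to0$. By Lemma 3.1, $v=-2T_k^{-1}\varphi$ is $O(q)$, so it is uniformly integrable. Also $(U-c)v+2\varphi\to0$ in distributions.

Along a subsequence, $\varphi'-b\int_0^yh_k$ therefore converges uniformly on $[0,1]$. The limit of $\varphi$ is a $C^1$ function satisfying
$$\varphi''+2\varphi/U=\Lambda,\qquad \varphi(0)=\varphi(2)=0,\qquad \varphi'(0)=b .$$
Testing with $U$ gives $\Lambda=0$. Then $U\varphi'-U'\varphi=0$, so $\varphi=bU/2$ and $b=2s$.

With $s\to0$ this proves the estimate by contradiction. The Fredholm alternative gives existence, and the case $s=1$ gives the asymptotics. ∎

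### 3.2. The neutral point

Let $\varphi$ be the solution with $k=s=1$ and $f=0$. Put $v=-2T_1^{-1}\varphi$ and $\omega=\Delta_1\varphi=\Lambda+v+bh_1$. The derivative $v'$ solves $T_1v'=-2\varphi'-U'v$ with Dirichlet conditions. Hence
$$|v|+\varrho|v'|\lesssim q,\qquad \frac\varphi c\to1\ \text{ and }\ \frac\kappa c\,v\to-N\ \text{ in }C^1_{loc}(z),\tag{3.3}$$
where
$$N(z)=i\int_0^\infty e^{-iz\tau-\tau^3/3}\,d\tau$$
is the unique bounded solution of $zN+iN''=1$. Plancherel's theorem gives
$$\int N^2=\int (N')^2=0,\qquad \int|N'|^2=\pi,\qquad \int N\operatorname{Im}N=i\pi I,\tag{3.4}$$
with $I=\int_0^\infty e^{-2\tau^3/3}d\tau=(3/2)^{1/3}\Gamma(4/3)$.

**Proposition 3.3.** *The function $\Lambda$ has exactly one zero $(c_+,\varepsilon_+)$ in $\mathcal R$, and (1.5) holds with $\nu_+=\alpha\varepsilon_+$. At this point there is an even solution of $\Delta_1T_1\phi^*+2\phi^*=0$ with $\phi^*=\phi^{*\prime}=0$ on the walls. It obeys the bound and the limit stated for $v$ in (3.3), and*
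$$\int\omega\phi^*\simeq8,\qquad i\varepsilon\int\Delta_1\omega\,\phi^*\simeq\frac8\mu .\tag{3.5}$$

*Proof.* **Step 1: the dispersion function.** Integration by parts gives
$$\int U\omega=-2\int\varphi-\alpha^2\int U\varphi,\qquad \int Uv=-2\int\varphi+(c+i\varepsilon\alpha^2)\int v .$$
Since $\int v\to-4$, $\int U^2=16/15$ and $\int Uh_1=O(\delta)$,
$$\tfrac43\Lambda=4c-\tfrac{16}{15}\alpha^2+o(c).$$

Next we use $\operatorname{Im}\int\omega\bar\varphi=0$. By (3.3), (3.4) and dominated convergence,
$$\operatorname{Im}\int v\bar\varphi=-\frac\varepsilon2\int\big(|v'|^2+\alpha^2|v|^2\big)=-2\pi c^2+o(c^2).$$
For $y=O(\delta)$ we have $\varphi=2Q+o(\delta)$, where $Q=y-\mu^{-1}+\mu^{-1}e^{-\mu y}$. By (3.1), $\operatorname{Im}\big(b\int h_1\bar\varphi\big)=4\sqrt2\,\delta+o(\delta)$. Thus
$$\tfrac43\operatorname{Im}\Lambda=2\pi c^2-4\sqrt2\,\delta+o(c^2).$$
So $\Lambda$ has degree $-1$ on $\mathcal R$. Every zero satisfies $c\simeq\frac4{15}\alpha^2$ and $\delta\simeq\pi c^2/(2\sqrt2)$, that is, $\varepsilon\simeq\pi^2c^5/8$.

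**Step 2: the adjoint mode at a zero.** Define $\mathcal Vg=\int_y^1\alpha^{-1}\sinh(\alpha(y'-y))g(y')\,dy'$, so that $\Delta_1\mathcal Vg=g$. We have $\mathcal V\mathsf e\lesssim\kappa^2\mathsf e$ and $|\mathcal Vh_1|\lesssim\delta\mathsf e$. By Lemma 3.1, the equation
$$r=-2T_1^{-1}\mathcal V(r-bh_1)$$
is a contraction in the norm $\sup|r|/\mathsf e$. Its solution satisfies $|r|+|r'|/m\lesssim\delta\mathsf e/\varrho$.

Set $\phi^*=v+r$. Then $\phi^{*\prime}(0)=0$ and
$$T_1\phi^*=-2\big(\varphi+\mathcal V(r-bh_1)\big),\tag{3.6}$$
which implies the adjoint equation. Pairing (1.4) with $\phi^*$ leaves $\omega'(0)\phi^*(0)=0$. As $\omega'(0)=-b\mu^2\ne0$, we get $\phi^*(0)=0$.

Both $v$ and $\phi^*$ tend to $-2$ in $L^2$, and $|\phi^*|\lesssim y/c$ near the wall. This proves the first relation in (3.5).

For $y=O(\delta)$, the right side of (3.6) is $-4(y-\mu^{-1})+o(\delta)$. Solving the initial value problem gives $\phi^*=4Q/c+o(\delta/c)$. Now
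$$i\varepsilon\int\Delta_1\omega\,\phi^*=-i\varepsilon\int(v'\phi^{*\prime}+\alpha^2v\phi^*)-b\int(U-c)h_1\phi^* .$$
The first term is $o(c^2)$ because $\int(N')^2=0$. The second is $16\int_0^\infty\mu e^{-\mu y}Q\,dy+o(\delta)=8/\mu+o(\delta)$.

**Step 3: uniqueness.** Differentiate $T_1\omega+2\varphi=\Lambda T_11$ at a zero and pair with $\phi^*$. Since $\int\phi^*T_11\to-8/3$, we obtain $\Lambda_c\simeq3$ and $\varepsilon\Lambda_\varepsilon\simeq-3/\mu$. Every zero has negative Jacobian, so there is exactly one. Finally, (3.5) shows that the eigenvalue is simple and that $\nu c'(\nu)\simeq1/\mu$. ∎

## 4. Decomposition of the vorticity

### 4.1. The a priori estimate

In Sections 4–7 we assume
$$\alpha^2/5\le c\le\alpha^2/3,\qquad 0<\varepsilon\le|\ln\alpha|\,\alpha^{10}.$$
Put $\ell=c\delta^{1/3}+\varepsilon^{1/3}$ and $L=M\ell$. The large absolute constant $M$ is fixed in Section 7.3. Until then, constants in $\lesssim$ do not depend on $M$, while those in $\lessapprox$ and $o(\cdot)$ may. We often use
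$$\delta^a|\ln\delta|\lessapprox c^{2a}\ \ (a>0),\qquad \ell\lessapprox c\delta^{1/3}\lessapprox c^{5/3},\qquad \varepsilon/\ell^3\le\min(1,\delta/c^2).$$

A solution of (1.2)–(1.3) with $\psi\not\equiv0$ and parameters in this range is *admissible* if
$$\begin{aligned}&|\psi|\le M\ell^2d/c,\qquad |\nabla\psi|\le c^{3/8}\ell&&\text{for }d\ge c/8,\\&|\psi|\le c\ell,\qquad |\nabla\psi|\le c^{21/20}&&\text{for }d\le c/8,\\&\|\nabla\psi\|\le c\ell^{1/2},\qquad \|w_0\|+\|w_0'\|_{L^2(d\ge c/8)}\le c^{4/5}.\end{aligned}\tag{4.1}$$

**Proposition 4.1.** *There are absolute constants $M,K$ such that, for small $\alpha$, every admissible solution satisfies (4.1) with all right sides halved. Moreover,*
$$c\simeq\tfrac4{15}\alpha^2,\qquad \varepsilon\le K\alpha^{10},\qquad 0<|s|\lesssim\ell^2/c,\qquad \|w\|\lesssim(c\delta)^{-1/2}|s|,$$
*and $\|\nabla(\psi-2\operatorname{Re}(se^{ix})U)\|=o(|s|)$. If $\varepsilon\le K^{-1}\alpha^{10}$, then $|s|\gtrsim\ell^2/c$.*

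Fix an admissible solution. Define $w^o$ by the linear Neumann problem
$$J(\Psi,w^o)+2\phi_x=\varepsilon\Delta w^o,\qquad w^o_y=0\ \text{on the walls},\qquad \int w^o=0.$$
This problem is uniquely solvable, since the operator and its adjoint annihilate only constants. Set $w^b=w-w^o$ and $\Omega=U'+w^o$. These functions have the symmetry in (1.3), and
$$J(\Psi,\Omega)=\varepsilon\Delta w^o,\qquad J(\Psi,w^b)=\varepsilon\Delta w^b,\qquad \langle w^b_y\rangle=0\ \text{on the walls}.$$
Write $\psi=\psi^o+\psi^b$, where $\Delta\psi^o=w^o_{\ne}$ and $\Delta\psi^b=w^b_{\ne}$ with Dirichlet conditions. We measure the solution by
$$D=\|\nabla w^o\|,\quad B=\|w^b\|,\quad S=(c\delta)^{1/2}D,\quad E=S+\delta^{1/2}B+\|\nabla\psi\|+\sup_y\frac{\|\psi\|_y}{d}.$$
Test the equation for $w^o$ with $w^o$, and use $\int\phi_xw=\int\psi^b_xw^b=0$. This gives
$$\Pi:=\int\phi_xw^b=\int\psi^o_xw^b=\tfrac12\varepsilon D^2=\tfrac12\delta S^2 .\tag{4.2}$$

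### 4.2. Streamline coordinates

Let $\Psi_0=\langle\Psi\rangle$ and $V=\Psi_0'=U-c+\phi_0'$. By (4.1), $|\phi_0'|\le c^{4/5}d^{1/2}$, and $V'=U'+o(1)$ for $d\ge c/8$. So $V$ has exactly two zeros, $y_c\simeq c/2$ and $2-y_c$. If $\rho$ is the distance to these zeros, then $|V|\sim\rho$. On $\{\rho\ge L/2\}$ we have $\Psi_y=V(1+o(1))$.

For $t\in\mathcal O=\{\rho\ge L\}$, define $Y(x,t)=t+\xi(x,t)$ near $t$ by $\Psi(x,Y)=\Psi_0(t)$. These are von Mises coordinates. Since $\Psi(x,Y)-\Psi(x,t)=-\psi(x,t)$, the function $Y$ is well defined for large $M$, and
$$|\xi|\lesssim\frac{|\psi(x,t)|}{\rho}\lesssim\ell,\qquad |\nabla\xi|\lesssim\frac{|\nabla\psi(x,Y)|+|V(Y)-V(t)|}{\rho}.\tag{4.3}$$
Thus $|\xi|\le L/10$ and $|\nabla\xi|\le\frac12$. Also $\xi=0$ on the walls, and $|\nabla\xi|=o(1)$ for $d\le c/4$. By the maximal inequality for $V'=U'+w_0$,
$$|V(Y)-V(t)|\le|\xi|V^*(t),\qquad V^*\lesssim1\ \text{ for }d\ge c/6,\qquad \|V^*\|_{L^2(d\le c/4)}\lesssim c^{1/2}.\tag{4.4}$$

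Let $\eta(x,\cdot)$ be the inverse of $Y(x,\cdot)$, and write $\tilde g(x,t)=g(x,Y(x,t))$. Let $(\Theta,u)$ be either $(\Omega,w^o)$ or $(w^b,w^b)$. Since $\Psi_y\,dy=V(t)\,dt$,
$$\int V\tilde\Theta_x\,\zeta\,dx\,dt=-\varepsilon\int\nabla u\cdot\nabla[\zeta(x,\eta)]\,dx\,dy .\tag{4.5}$$
Here $\zeta$ is Lipschitz and vanishes at $\rho=L$. In the case of $w^b$, it must also vanish on the walls.

Now test with a Lipschitz function of $\eta$, extended by constants across the critical layers. The boundary term vanishes because $\langle u_y\rangle=0$. Hence
$$\int H(\eta)\,\nabla\eta\cdot\nabla u=0\qquad\text{for every bounded $H$ supported in }\mathcal O.\tag{4.6}$$

### 4.3. The variational bound

**Lemma 4.2.** *If $G$ is Lipschitz and $J(\Psi,G)=0$, then $D\le\|\nabla(G-U')\|$. In particular,*
$$D^2\lesssim M\ell,\qquad S\lesssim M^{1/2}\ell^2/c .\tag{4.7}$$

*Proof.* Test $J(\Psi,\Omega-G)=\varepsilon\Delta w^o$ with $\Omega-G$. This gives $D^2=\int\nabla w^o\cdot\nabla(G-U')$ and proves the first claim.

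Choose a continuous $G$ that is constant between the streamlines $\eta=y_c\pm L$, and in the reflected band, and equals $-2\eta$ plus a constant on each remaining region. Then $D^2\lesssim L+\|\nabla\xi\|^2$.

For $d\ge c/6$ we have $|\nabla\xi|\lesssim\ell/\rho$, which contributes $O(\ell)$. For $d\le c/6$ we have $\|\xi\|_t\lesssim c^{-1/2}\|\nabla\psi\|$. By (4.3) and (4.4),
$$\|\nabla\xi\|_{L^2(d\le c/6)}\lesssim c^{-1}\|\nabla\psi\|\le\ell^{1/2}.\tag{4.8}$$
The bound on $S$ follows from $c\delta\le\ell^3/c^2$. ∎

## 5. The wall layer

In this section $\tilde w=\widetilde{w^b}$.

**Lemma 5.1.** *We have $\|w^b\|_{H^1(d\ge c/50)}\lesssim\delta^{20}B$. For some absolute $\gamma>0$, on $0\le t\le c/20$,*
$$\|e^{\gamma t/\delta}\tilde w\|+\|te^{\gamma t/\delta}\nabla\tilde w\|+\delta^{-1}\|te^{\gamma t/\delta}\tilde w\|_{L^2_tH^{1/2}_x}\lesssim B .\tag{5.1}$$

*Proof.* Let $W(t)=\min(t,\delta)\exp(\gamma_0\min(t,c/100)/\delta)$, extended symmetrically about $t=1$. Let $\beta=1$ on $[0,c/20]$ and $\beta=0$ beyond $c/10$. Put
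$$X_1=\|W(\eta)\nabla w^b\|,\qquad X_2=\delta^{-1}\|\beta W|\partial_x|^{1/2}\tilde w\|,$$
where $W(\eta)$ is constant across the middle of the channel. Then $\|W'\tilde w_{\ne}\|\lesssim B+\gamma_0X_2$.

Test the equation with $W(\eta)^2w^b$. The transport term vanishes. By (4.6) we may replace $\tilde w$ by $\tilde w_{\ne}$ in the term containing $W'$. Hence
$$X_1\lesssim\|W'\tilde w_{\ne}\|\lesssim B+\gamma_0X_2 .$$

Next use (4.5) with $\zeta=\beta^2W^2\mathcal H\tilde w$, where $\mathcal H$ is the Hilbert transform in $x$, as in [Ka]. Since $-V\sim c=\varepsilon/\delta^2$,
$$X_2^2\lesssim X_1^2+X_1\big(B+\gamma_0X_2+\delta c^{-1}X_2\big).$$
For small $\gamma_0$, the two inequalities give $X_1+X_2\lesssim B$.

On $\{d\ge c/50\}$ the function $w^b$ has mean zero, by symmetry. Poincaré's inequality bounds its $H^1$ norm there by $C(\alpha\delta)^{-1}e^{-\gamma_0c/(100\delta)}B$. As $c/\delta\ge\delta^{-1/3}$, the first claim follows.

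Finally, apply the Hardy inequality $\|e^{\gamma t/\delta}g\|\lesssim\|\min(t,\delta)e^{\gamma t/\delta}g_t\|$ to $g=\beta\tilde w$, with $\gamma=\gamma_0/20$. After decreasing $\gamma$, we obtain (5.1). ∎

The explicit Dirichlet Green function of $\Delta_k$ satisfies
$$|G_k(y,y')|\le\min\Big(d(y),d(y'),\frac1{\alpha|k|}\Big)e^{-\alpha|k||y-y'|},\qquad |\partial_{y'}G_k|\le1 .\tag{5.2}$$
Together with Lemma 5.1 and Hardy's inequality, this gives
$$\int\|w^b\|_y\,dy\lesssim\delta^{1/2}B,\qquad \|\psi^b\|_y\lesssim\min(d,\delta)\,\delta^{1/2}B,\qquad \|\nabla\psi^b\|\lesssim\delta B .\tag{5.3}$$
Summing over $k$ by Cauchy–Schwarz, we also get
$$|\psi^b|\lesssim(\alpha c)^{-1/2}\delta E=o(cE)\qquad\text{for }d\ge c/8 .\tag{5.4}$$

**Lemma 5.2.** *We have $\int_0^1(\mu y-1)w^b_1\,dy=o(E)$.*

*Proof.* In (4.5) take $\zeta=e^{-ix}\zeta_1(t)$ with $\zeta_1=e^{-\mu t}-1+\mu t$, cut off between $c/40$ and $c/20$. Then $|\nabla\zeta|\lesssim t/\delta^2$.

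Near the wall, $\nabla\xi=o(1)$ and $V=-c(1+o(1)+O(t/c))$. By (5.1), replacing $V$ by $-c$ and the change of variables by the identity causes an error $o(cE)$. Therefore
$$-ic\int\tilde w_1\zeta_1=\varepsilon\int\tilde w_1\zeta_1''+o(cE).$$
Since $\varepsilon\mu^2=-ic$, this says that $\int(\mu t-1)\tilde w_1\,dt=o(E)$. Returning to the variable $y$ costs another $o(E)$. ∎

## 6. The critical layer and the outer flow

Put
$$Z=E(1+cL^{-1/2}),\qquad \|F\|_*=\int\|F\|_y\,dy+c^{1/2}\|F\|_{L^2(d\le c/4)}.$$
The definitions give $D\lessapprox cEL^{-3/2}\le Z/L$ and $L^{1/2}Z\lessapprox c^{5/6}E$.

### 6.1. Reduction to the Rayleigh equation

**Lemma 6.1.** *Let $R=w^o_{\ne}+2\psi V^{-1}\mathbf 1_{\rho\ge4L}$. Then*
$$\|w^o_{\ne}\|+\|\rho\nabla w^o\|_{L^2(\rho\ge3L)}\lessapprox Z,\qquad \|R\|_*\lessapprox c^{5/6}E .$$

*Proof.* By (4.3) and (4.4), $\|\psi/\rho\|_{L^2(\mathcal O)}+\|\rho\nabla\xi\|\lesssim Z$. Let $f=\tilde\Omega_{\ne}$. Since $\tilde\Omega=\widetilde{w^o}-2\xi+U'(t)$, we have $\|\nabla f\|\lessapprox Z/L$.

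**Step 1: oscillation along streamlines.** Let $\beta$ vanish for $\rho\le L$ and equal $1$ for $\rho\ge2L$. Use (4.5) with $\zeta=-\operatorname{sgn}(V)\beta^2\partial_x^{-1}f$. This gives
$$\|\rho^{1/2}\beta f\|^2\lesssim\varepsilon D\big(\|\nabla f\|+L^{-3/2}\|\rho^{1/2}\beta f\|\big),$$
and hence $\|\rho^{1/2}\beta f\|\lessapprox\varepsilon^{1/2}Z/L$. We have $\varepsilon L^{-3}|\ln L|\lesssim\delta|\ln\delta|/c^2\lessapprox1$. By Cauchy–Schwarz,
$$\|\beta f\|\lessapprox Z,\qquad \|\beta f\|_*\lessapprox L^{1/2}Z .\tag{6.1}$$

**Step 2: the weighted gradient bound.** Use (4.5) with $\zeta=W^2f$, where $W=(\rho-2L)_+$. The left side vanishes. The gradient of $f(x,\eta)$ differs from $\nabla w^o-2\nabla(y-\eta)$ by a function of $\eta$ times $\nabla\eta$. By (4.6) this difference contributes nothing. Thus
$$\|W(\eta)\nabla w^o\|\lesssim\|\rho\nabla\xi\|+\|\beta f\|\lessapprox Z .$$

**Step 3: the remainder.** On $\mathcal O$,
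$$w^o_{\ne}=-\frac{2\psi}V+f+(R_1+R_2)_{\ne},\qquad R_1=2\Big(\xi+\frac\psi V\Big),\quad R_2=-\int_t^Yw^o_y\,dy .\tag{6.2}$$
The definition of $Y$ gives $V(t)\xi+\psi(x,t)=-\int_t^Y(V-V(t)+\psi_y)\,dy$. Hence
$$\|R_1\|_t\lesssim E\,d\,\rho^{-2}\big(\sup_x|\xi|+c^{3/8}\ell\big)\quad(d\ge c/6),\qquad \|R_1\|_t\lesssim E\quad(d\le c/4).\tag{6.3}$$
For $\rho\ge4L$,
$$|R_2|\lesssim\sup_x|\xi|\cdot\min\Big(\mathcal Mw^o_y,\ \rho^{-1}\mathcal M(\mathbf 1_{\rho\ge3L}\,\rho w^o_y)\Big).\tag{6.4}$$
In particular $\|\rho R_2\|\lessapprox LZ$ there. So on $\{\rho\ge4L\}$, both $R_1$ and $R_2$ obey the bounds (6.1).

For $\rho(y)\le4L$, comparison with the adjacent band gives
$$\|w^o_{\ne}\|_y\lesssim L^{-1}\int_{4L\le\rho\le5L}\|w^o_{\ne}\|_t\,dt+L^{1/2}D\lessapprox L^{-1/2}Z .$$
This completes the proof. ∎

Since $w^o_0(1)=0$, we have $\|w^o_0\|\lesssim D$. Lemma 6.1 now implies
$$\|w_{\ne}\|\lesssim\delta^{-1/2}E,\qquad \|w\|+\sup_y\|w^o\|_y\lesssim(c\delta)^{-1/2}E .\tag{6.5}$$

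### 6.2. The outer stream function

Write
$$\psi^o=\sum_{k\ne0}s_kUe^{ikx}+\chi,\qquad \int_0^2U\chi\,dy=0 .$$

**Lemma 6.2.** *We have*
$$\|\nabla\chi\|+\sup_y\frac{\|\chi\|_y}d\lessapprox c^{4/5}E,\qquad \sup\frac{|\chi|}{d+c}+\sup_{d\le c/8}\frac{\||\partial_x|^{1/2}\chi\|_y}d\lessapprox c^{1/20}E .$$

*Proof.* **Step 1: the source.** We have $\Delta\psi^o+2\psi^o/U=F$, where
$$F=R-2\psi\big(V^{-1}\mathbf 1_{\rho\ge4L}-U^{-1}\big)-2\psi^b/U .$$
To avoid a factor $|\ln\nu|$, we separate the principal value. For $y\le1$ put
$$F^{(2)}=-\frac{2\psi(x,y_c)}{V'(y_c)(y-y_c)}\mathbf 1_{4L\le\rho\le c^2},$$
and extend it by symmetry. Let $F^{(1)}=F-F^{(2)}$.

For $\rho\le c^2$, we have $\|\psi(\cdot,y)-\psi(\cdot,y_c)\|_{L^2_x}\le\rho^{1/2}E$ and $V=V'(y_c)(y-y_c)+O(\rho^{3/2})$. For $\rho\ge c^2$, we have
$$\|\psi(V^{-1}-U^{-1})\|_y\lesssim E\,(c+c^{4/5}d^{1/2})/\rho .$$
With Lemma 6.1 and (5.3), these bounds give $\|F^{(1)}\|_*\lessapprox c^{4/5}E$. The kernel in $F^{(2)}$ is odd, and $\|\psi\|_{y_c}\lesssim cE$. Hence $\|F\|_{L^2_xH^{-1}_y}\lessapprox c^{4/5}E$.

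**Step 2: energy.** On $H^1_0(0,2)$, the form
$$\int|g'|^2-2|g|^2/U=\int U^2|(g/U)'|^2$$
vanishes only on multiples of $U$. Its potential term is compact, so the form is coercive on the functions orthogonal to $U$. Testing with $\chi$ gives $\|\nabla\chi\|\lessapprox c^{4/5}E$.

The function $U$ is an eigenfunction of $\Delta_k+2/U$. Therefore $\Delta\chi$ differs from $F$ by $2\chi/U$ and by the projection of $F$ on $U$. Both are $\lessapprox c^{4/5}E$ in $L^2$, and we include them in $F^{(1)}$.

**Step 3: Green's function.** Let $g_k=\min(d,1/(\alpha|k|))$. By (5.2), $F^{(1)}$ contributes at most $g_k\int|F^{(1)}_k|$ to $|\chi_k(y)|$. For $d\le c/8$, it contributes at most a constant times
$$d\Big(e^{-\alpha|k|c/8}\int|F^{(1)}_k|+(\alpha|k|)^{-1/2}\|F^{(1)}_k\|_{L^2(d\le c/4)}\Big).$$

For $d\ge c/8$, oddness bounds the contribution of $F^{(2)}$ by
$$C|\psi_k(y_c)|\int_0^{c^2}\min(\tau,g_k)\frac{d\tau}\tau\lesssim|\psi_k(y_c)|\min\big(d,\ g_k\ln(2+|k|)\big).$$
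For $d\le c/8$ we use $|\partial_{y'}G_k|\lesssim d(1+\alpha|k|)e^{-\alpha|k||y-y'|}$ on the support of $F^{(2)}$. The contribution is then $\lesssim|\psi_k(y_c)|\,d\,e^{-\alpha|k|c/8}$.

The remaining estimates follow by summing in $k$, since
$$\|g_k\ln(2+|k|)\|_{\ell^2}\lessapprox(d+c)c^{-3/4},\qquad |k|^{1/2}e^{-\alpha|k|c/8}\lesssim c^{-3/4}.\qquad∎$$

## 7. Dispersion relation

### 7.1. The wave speed

Integrate the $k$-th mode of the equation for $w^o$ over $[0,2]$. This gives
$$\alpha^2k^2\int U\psi^o_k+(c+i\varepsilon\alpha^2k)\int w^o_k=2\int\psi^b_k+\int(\phi_yw^o)_k .\tag{7.1}$$
Here $\int U\psi^o_k=\frac{16}{15}s_k$ and $\int w^o_k=-4s_k+[\chi_k']_0^2-\alpha^2k^2\int\psi^o_k$. The no-slip condition gives
$$\int\phi_yw^o\,dy=\alpha^2\partial_x\int\phi_x\phi_y\,dy-\int\phi_yw^b\,dy .$$
Since $|\phi_y|\lesssim c^{4/5}$, the function $\int\phi_x\phi_y\,dy$ is $o(E)$ in $L^2_x$. Since $\phi_y=o(c)$ near the walls, the last integral is $o(cE)$ in $L^2_x$. By (5.3) and Lemmas 6.1 and 6.2, (7.1) becomes
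$$\Big(4c-\big(\tfrac{16}{15}-\tfrac43c\big)\alpha^2k^2\Big)s_k=c|k|e_k,\qquad \|e\|_{\ell^2}=o(E).$$
Therefore
$$\sum_{|k|\ge2}k^2|s_k|^2=o(E^2),\qquad \big|c-\tfrac4{15}\alpha^2\big|\,|s_1|=o(cE),\qquad s=s_1+o(E).\tag{7.2}$$
The condition $\psi_1'(0)=0$ gives
$$\int_0^1w^b_1\,dy=2s+o(E).\tag{7.3}$$
In particular $|s|\lesssim\delta^{1/2}B+o(E)$. With (5.3), (7.2) and Lemma 6.2, this yields $E\lesssim S+\delta^{1/2}B$.

### 7.2. The energy balance

**Lemma 7.1.** *We have $\Pi=\delta^2B^2+o(\delta E^2)$. Consequently $E\lesssim S$.*

*Proof.* Let $\check\phi=\phi-\phi|_{y=0}$. For $y\le c/20$, define $\theta$ near $y$ by $\Psi_p(\theta)=\Psi_p(y)+\check\phi$. Then $|y-\theta|\lesssim|\check\phi|/c$ and $J(\Psi,y-\theta)=-\phi_x$. The function $y-\theta$ and its gradient vanish on the wall. Moreover,
$$\Delta(y-\theta)=\frac{U'(y)+w}{c-U(\theta)}-\frac{U'(\theta)|\nabla\Psi|^2}{(c-U(\theta))^3}=\frac wc+O\Big(\frac{y|w|+|\nabla\phi|+|\check\phi|/y}{c^2}\Big).$$

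Test the equation for $w^b$ with $y-\theta$, cut off between $c/40$ and $c/20$. Do the same at the upper wall. The cutoff errors are negligible by Lemma 5.1. Hardy's inequality and $\|d\,w^b\|\lesssim\delta B$ give
$$\Pi=\delta^2\int ww^b+O(\varepsilon c^{-2}\delta B\|w\|)+o(\delta E^2).$$
By (6.5), the middle term is $O(\delta^2c^{-3/2}E^2)$, and $\delta^2|\int w^ow^b|\lesssim\delta(\delta/c)^{1/2}E^2$. Both are $o(\delta E^2)$. The last claim follows from (4.2). ∎

By (4.7), we now have the absolute bounds
$$E\lesssim M^{1/2}\ell^2/c,\qquad Z\lessapprox\ell\,(\delta^{1/3}+c^{1/2}\delta^{1/6})\lessapprox c^{7/3},\qquad D\lessapprox c^{5/6}.\tag{7.4}$$

**Lemma 7.2.** *Let $\Pi_1=2\operatorname{Re}\int i\psi^o_1\overline{w^b_1}\,dy$. Then*
$$\Pi\simeq\Pi_1\simeq8\sqrt2\,\delta|s|^2,\qquad S^2\simeq16\sqrt2\,|s|^2,\qquad E\sim|s| .$$

*Proof.* We have $\psi^o_1=sU+o(E)d$. Lemma 5.2 and (7.3) give
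$$\Pi_1=16|s|^2\operatorname{Re}(i/\bar\mu)+o(\delta E^2)=8\sqrt2\,\delta|s|^2+o(\delta E^2).$$
Let $\psi^h$ be the part of $\psi^o$ with $|k|\ge2$. Since $E\lesssim S$, it remains to prove $\int\psi^h_xw^b=o(\delta E^2)$. Only the region $\eta\le c/20$ and its reflection matter.

Put $\mathsf p(x)=\sup_y|\psi^h_{xy}|$. In streamline coordinates, the integral over this region is
$$\int\psi^h_x(x,t)\,\tilde w\,dx\,dt+O\Big(\int\mathsf p\,\big(|\xi|/t+|\xi_t|\big)\,t|\tilde w|\Big),\qquad \tilde w=\widetilde{w^b}.\tag{7.5}$$
By (7.2) and Lemma 6.2, $\||\partial_x|^{1/2}\psi^h\|_t=o(E)t$. So the first term is $o(E)\delta^{3/2}B$, by (5.1).

For the second term, (4.3), (4.4), (6.5) and Hardy's inequality for $\psi_y$ give
$$\big\|e^{-\gamma t/\delta}(|\xi|/t+|\xi_t|)\big\|\lesssim c^{-1}\delta^{1/2}E .$$
Since $H^{1/2}(\mathbb T)\subset L^{48}$, Hölder's inequality bounds that term by $C\|\mathsf p\|_{L^{48/23}}\,c^{-1}\delta E^2$.

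The function $g=\psi^h_{xy}$ has mean zero in each variable. Elliptic estimates give $\|g\|\lessapprox Z/\alpha$, $\|g_y\|\lesssim D/\alpha$ and $\|g_x\|\lesssim D/\alpha^2$. By (7.4),
$$\|\mathsf p\|_{L^2}\lesssim(\|g\|\|g_y\|)^{1/2}\lessapprox c^{13/12},\qquad \|\mathsf p\|_{L^4}\lesssim(\|g\|\|g_x\|\|g_y\|^2)^{1/4}\lessapprox c^{7/12}.$$
Interpolation gives $\|\mathsf p\|_{L^{48/23}}\lessapprox c^{25/24}=o(c)$. ∎

It follows that $s\ne0$ and, by (7.2), that $c\simeq\frac4{15}\alpha^2$. The $L^2$ assertions of Proposition 4.1 follow from (5.3), (6.5), (7.2) and Lemma 6.2. Using (5.4) as well, we obtain
$$\psi=2\operatorname{Re}(se^{ix})U+o(|s|)\,d\qquad\text{for }d\ge c/8 .\tag{7.6}$$

### 7.3. Improvement of the hypotheses

By (7.4) and (7.6), $|\psi|\le C_1M^{1/2}\ell^2d/c$ for $d\ge c/8$, with $C_1$ absolute. We now fix $M\ge4C_1^2$, large enough for Section 4.2. This improves the first inequality in (4.1).

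For the other pointwise bounds we use the Brezis–Gallouët inequality [BG]. In our scaling it reads
$$\|g\|_\infty\lesssim\alpha^{-1/2}\big(|\ln\delta|^{1/2}\|g\|_{H^1}+\delta^{20}\|g\|_{H^2}\big).$$
Since $|\nabla\Psi|\lesssim1$, equation (1.2) and clamped biharmonic regularity give $\|\psi\|_{H^3}\lesssim(\varepsilon\alpha)^{-1}\lesssim\delta^{-3}$. Also $\|\psi^o\|_{H^3}\lesssim1$. So the last term is always negligible. The bounds (7.4) then give the following.

* Everywhere, (6.5) gives $|\nabla\psi|\lessapprox c^{-1/4}|\ln\delta|\,c\delta^{1/6}\lessapprox c^{13/12}$.
* Let $\beta$ vanish for $d\le c/16$ and equal $1$ for $d\ge c/8$. By (5.3), $\|\beta\psi^b\|_{H^2}\lesssim c^{-1}\delta B\lessapprox E$. Also $\|\psi^o\|_{H^2}\lessapprox Z$. Hence $|\nabla\psi|\lessapprox c^{5/12}\ell$ for $d\ge c/8$.
* For $d\le c/8$ we have $|\psi^o|\lesssim cE$ and, by (5.3), $|\psi^b|\lessapprox c^{3/4}\ell^2/c$. Both are $o(c\ell)$.

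Finally, $\|\nabla\psi\|\le E=o(c\ell^{1/2})$, and $\|w_0\|+\|w_0'\|_{L^2(d\ge c/8)}\lesssim D+B\lessapprox c^{5/6}$. Thus every inequality in (4.1) holds with its right side halved.

### 7.4. The upper bound on the viscosity

Suppose $\varepsilon\ge\alpha^{10}$. Then $L\sim\varepsilon^{1/3}$, $Z\lesssim E$, and $\|\psi_1'\|_\infty\lesssim\|w_1\|_{L^1}\lessapprox E$. Put $\mathcal A=cE+\varepsilon^{1/2}D$. We first show that
$$\int_{\rho\ge4L}d\,\big(\|R_1\|_t+\|R_2\|_t\big)\,dt\lesssim c\mathcal A .\tag{7.7}$$
For $d\ge c/6$ we have $|\xi|\lesssim\ell^2d/(c\rho)$. By (6.3), $R_1$ contributes $\lesssim E(c^2+c^{3/8}\ell+\ell^2/c)\lesssim c^2E$. By (6.4), $R_2$ contributes $\lesssim cL^{3/2}D$ on $c/6\le d\le2c$. Elsewhere it contributes $\lessapprox(\ell^2/c+c^{1/2}\ell)Z=o(c^2E)$. This proves (7.7).

By (4.5), $|\int Vf_1\zeta\,dt|\lesssim\varepsilon D\|\zeta\|_{H^1}$ for $\zeta(t)$ supported in $\mathcal O$. We apply this twice.

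First take $\zeta=\beta/V$, where $\beta$ is a bump on $\{4L\le\rho\le5L\}$. With (6.2) and (7.7), this gives $|\int\beta w^o_1|\lesssim\mathcal A$. Since $\|w^{o\prime}_1\|\le D$, it follows that $\int_{\rho\le5L}|w^o_1|\lesssim\mathcal A$.

Next take $\zeta=\beta\bar\psi_1/V$, where $\beta$ rises from $0$ at $\rho=4L$ to $1$ at $\rho=5L$. Then $\|\zeta\|_{H^1}\lesssim cEL^{-3/2}$, so $|\int\beta\bar\psi_1f_1|\lesssim cE\mathcal A$.

As in (4.2), $\Pi_1=2\operatorname{Im}\int\psi_1\overline{w^o_1}$. The term $-2\psi/V$ in (6.2) contributes nothing to this imaginary part. Since $|\psi_1|\le Ed$, we conclude that
$$\delta E^2\sim\Pi_1\lesssim cE\mathcal A\lesssim cE\,(cE+\delta^{1/2}E).$$
Hence $\delta\lesssim c^2$. This gives $\varepsilon\le K\alpha^{10}$ with $K$ absolute.

### 7.5. The amplitude

Translate so that $s>0$, and put $A=2cs$. Let $\lambda\sim\ell$ satisfy $A\le\lambda^2$, and set $P=(\Psi-\Psi_0(y_c))/\lambda^2$.

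Let $\vartheta(x,p)$ be smooth, with zero mean in $x$, and vanishing for large $p$. On the lower half of the channel, (7.6) shows that $\vartheta(x,P)$ is supported in $\rho\lesssim\lambda$. Put $\zeta=(\partial_x^{-1}\vartheta_p)(x,P)$. Then
$$J(\Psi,\zeta)=\lambda^2\partial_y[\vartheta(x,P)],\qquad \|\nabla\zeta\|\lesssim\lambda^{-1/2}.$$
Testing $J(\Psi,\Omega)=\varepsilon\Delta w^o$ with $\zeta$ gives $\int\vartheta(x,P)(w^o_y-2)=O(\varepsilon\lambda^{-5/2}D)$. With integrals over the lower half, this yields
$$2\Big|\int\vartheta(x,P)\Big|\le\frac D{\sqrt2}\,\|\vartheta(x,P)\|+C_\vartheta\,\varepsilon\lambda^{-5/2}D .\tag{7.8}$$

*End of the proof of Proposition 4.1.* Let $\lambda=\sigma\ell$ with a small absolute $\sigma$. Enlarge $K$ so that $\varepsilon\le K^{-1}\alpha^{10}$ implies $\varepsilon\le\lambda^3$. In this range $\ell^{3/2}D\lesssim cS\lesssim A$.

Suppose that $A\le\sigma\lambda^2$. Take $\vartheta=\mathcal G(p)\cos x$, where $\mathcal G$ is nonincreasing, $\mathcal G'(0)<0$, and $\mathcal G=0$ for $p\ge1$. By (7.6), $\psi=A\cos x+o(A)$ on the support. A Taylor expansion gives $|\int\vartheta(x,P)|\gtrsim A/\lambda$.

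Then (7.8) gives $A\lesssim\lambda^{3/2}D\lesssim\sigma^{3/2}A$, which is false for small $\sigma$. Hence $A>\sigma^3\ell^2$. ∎

**Lemma 7.3.** *Along any sequence of admissible solutions with $\alpha\to0$ and $\varepsilon/\alpha^{10}\to0$, we have $D^2/A^{1/2}\to8C_*$.*

*Proof.* Now $A\sim\ell^2$ and $\varepsilon=o(\ell^3)$. Take $\lambda=A^{1/2}$ and $z=(y-y_c)/\lambda$. By (4.1) and (7.6), locally uniformly,
$$P\to P_*=z^2+\cos x,\qquad \lambda\nabla P\to(0,2z).$$
Define $\vartheta_*=2$ for $p<1$, and $\vartheta_*=2-2\sqrt{p-\cos x}/n(p)$ for $p>1$. Changing variables from $z$ to $p$, and using $\langle(p-\cos x)^{-1/2}\rangle=2n'(p)$, we find
$$\int_{\mathbb T\times\mathbb R}\vartheta_*(x,P_*)=2C_*,\qquad \int_{\mathbb T\times\mathbb R}\vartheta_*(x,P_*)^2=4C_* .\tag{7.9}$$

*Upper bound.* Fix $\sigma>0$ small and $R$ large. In Lemma 4.2 choose a continuous $G$ as follows, and symmetrically in the upper half:

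* $G$ is constant on $\{P\le1+\sigma\}$;
* $dG=\mp\lambda\,dP/n(P)$ on $\{1+\sigma\le P\le R,\ \pm z>0\}$;
* $dG=-2\,d\eta$ elsewhere.

The last region contributes $O(\ell R^{-1/2})+o(\ell)$ to $\|\nabla(G-U')\|^2$, by (4.3), (4.8) and (7.4). In the middle region, $\nabla(G-U')\to(0,\vartheta_*)$. Letting $\sigma\to0$ and $R\to\infty$, and counting both layers, we get $\limsup D^2/\lambda\le8C_*$.

*Lower bound.* Use (7.8) with $\vartheta=\beta(p)\vartheta_*$, where $\beta$ vanishes near $p=1$ and for large $p$. For $p>1$ this function has zero mean in $x$. For $p<1$ we restore zero mean by changing $\vartheta$ near $x=0$. This does not affect $\vartheta(x,P)$, because $P_*\ge\cos x$.

Pass to the limit, and then let $\beta\to1$. By (7.9), $\liminf D^2/\lambda\ge2(4C_*)^2/(4C_*)=8C_*$. ∎

### 7.6. Absence of resonances

**Lemma 7.4.** *For $(c,\varepsilon)\in\mathcal R$ and $|k|\ge2$, equation (1.4) has no nonzero no-slip solution with the parity prescribed by (1.3).*

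*Proof.* Let $\psi=\operatorname{Re}(\phi_ke^{ikx})$ be such a solution. Repeat Sections 4.1–7.2 with $\Psi=\Psi_p$, $V=U-c$, $Y=t$ and $\eta=y$, omitting Lemma 4.2 and (7.4). Section 5 and Lemma 6.2 are unchanged. The other steps simplify as follows.

* In Lemma 6.1 put $\xi=-\psi/V$ and $f=w^o-2\xi$. Then $Vf_x=\varepsilon\Delta w^o$ and $\|\rho\nabla\xi\|\lesssim Z$, and (6.2) holds with $R_1=R_2=0$.
* The last term of (7.1) is absent.
* In Lemma 7.1 the test function is $\psi/(c-U)$ in place of $y-\theta$.
* The error term in (7.5) is absent. It was the only term that required (7.4).

We obtain $E\lesssim|s|=0$. ∎

## 8. Traveling waves bifurcation

### 8.1. The local curve

Let $\mathcal X$ be the space of real $H^4$ functions satisfying (1.3). The operator $\Delta^2$ maps $\mathcal X$ isomorphically onto the $L^2$ functions with the same symmetry. Write $\phi=s\Phi$ with $s\in\mathbb R$. The problem becomes
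$$\Phi=\varepsilon^{-1}\Delta^{-2}\big[J(\Psi_p+s\Phi,\Delta\Phi)+2\Phi_x\big],\qquad \tfrac34\int\Phi_1=1 .\tag{8.1}$$
In the unknown $(\Phi,c,\ln\varepsilon)\in\mathcal X\times\mathbb R^2$, this is an analytic compact perturbation of the identity. Its solutions are smooth. At $s=0$ it has the solution $u_+=(2\operatorname{Re}(\varphi e^{ix}),c_+,\ln\varepsilon_+)$.

The derivative at $u_+$ is injective, and hence invertible. Indeed, in an element of its kernel the mean vanishes, and so do the modes $|k|\ge2$, by Lemma 7.4. Pair the first mode with $\phi^*$. By (3.5), and since $\mu$ is not real, the variations of $c$ and $\varepsilon$ vanish. Lemma 3.2 then shows that the first mode vanishes.

The implicit function theorem gives a unique analytic curve through $(u_+,0)$. By the symmetry $x\mapsto x+\pi$, the functions $c_s$ and $\varepsilon_s$ are even in $s$.

### 8.2. The Landau coefficient

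*Proof of Theorem 1.1.* Expand
$$\phi=2s\operatorname{Re}(\varphi e^{ix})+s^2\big(\varphi_0+2\operatorname{Re}(\varphi_2e^{2ix})\big)+O(s^3),\qquad \omega_k=\Delta_k\varphi_k .$$
Let $c_2$ and $\varepsilon_2$ be the coefficients of $s^2$ in $c_s$ and $\varepsilon_s$. At second order,
$$\varepsilon\omega_0'=2\operatorname{Im}(\varphi\bar\omega),\qquad T_2\omega_2+2\varphi_2=F_2:=\tfrac12(\varphi\omega'-\varphi'\omega).$$
Pair the first mode of the third-order equation with $\phi^*$ and integrate by parts. This gives
$$c_2\int\omega\phi^*-i\varepsilon_2\int\Delta_1\omega\,\phi^*=I_1+I_2+I_3,\tag{8.2}$$
where
$$I_1=-\int\varphi\omega_0'\phi^*,\qquad I_2=\int\omega_2(\bar\varphi'\phi^*-\bar\varphi\phi^{*\prime}),\qquad I_3=\int\varphi_0'\omega\phi^*+\bar\omega(\varphi_2'\phi^*+2\varphi_2\phi^{*\prime}).$$
The reference size is $\int q^4/\varrho\sim c^4\kappa^{-4}\sim c^{-8/3}$. This integral concentrates on $z=O(1)$.

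**The mean flow.** Since $2\varphi=-T_1v$,
$$\omega_0'=-\big(\operatorname{Re}\bar vv'\big)'+|v'|^2+\alpha^2|v|^2+O(\varepsilon^{-1}\mathsf e).\tag{8.3}$$
The last term contributes $O(\delta^2/\varepsilon)=O(c^{-1})$ to $I_1$. After one integration by parts, the rest of the integrand is $O(q^4/\varrho)$, so dominated convergence applies. In the critical layer, $\kappa^4c^{-2}\omega_0'\to\operatorname{Im}N$. Counting both layers and using (3.4),
$$I_1\simeq2c^4\kappa^{-4}\int N\operatorname{Im}N=2\pi iI\,c^4\kappa^{-4}.$$
Moreover, (8.3) and $\omega_0(1)=0$ give $\|\varphi_0'\|_\infty\le\|\omega_0\|_{L^1}\lesssim c^3\kappa^{-3}\sim c^{-2}$.

**The second harmonic.** We have $|F_2|\lesssim q^2+\mathsf e/\delta$. So $f=T_2^{-1}F_2$ satisfies $|f|\lesssim(q^2+\mathsf e/\delta)/\varrho$ and $\|f\|_{L^1}\lesssim c^{-4/3}$. By Lemmas 3.1 and 3.2,
$$\|\varphi_2'\|_\infty\lesssim c^{-4/3},\qquad |\omega_2-f|\lesssim c^{-4/3}(q+\mathsf e/\delta).$$
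Since $\int q^3\lesssim c^{-1/3}$, we get $I_3=O(c^{-2})$. For the same reason, $\omega_2-f$ contributes $O(c^{-5/3})$ to $I_2$.

In the critical layer, $-4\kappa^3c^{-2}f$ converges to the bounded solution $N_2$ of $zN_2+\frac i2N_2''=N'$. Explicitly,
$$N_2=\int_0^\infty g(\tau)e^{-iz\tau}d\tau,\qquad g'+\tfrac12\tau^2g=i\tau e^{-\tau^3/3},\quad g(0)=0 .$$
By dominated convergence, $\kappa^4c^{-4}I_2$ tends to a multiple of $\int N_2N'$. This integral is zero, because both factors have Fourier support in the same half-line.

**Conclusion.** Divide (8.2) by $\int\omega\phi^*$ and take imaginary parts. As $c_2$ is real, (3.5) gives
$$-\frac{\varepsilon_2}{\varepsilon_+}\,\frac\delta{\sqrt2}\simeq\frac{\pi I}4c^4\kappa^{-4}.$$
Now $\delta/\sqrt2\simeq\pi c^2/4$ and $\kappa^3\simeq\pi^2c^5/16$. Hence $\mathsf L=-\varepsilon_2/\varepsilon_+\simeq I(4/\pi)^{8/3}c^{-14/3}$. ∎

### 8.3. Global continuation

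We use the Leray–Schauder continuation principle in the following form; see [Ra]. Suppose that $u=\mathcal K(u,s)$, with $\mathcal K$ completely continuous and $C^1$, has a nondegenerate solution $u_+$ at $s=0$. Then the component of $(u_+,0)$ in the set of solutions with $s\ge0$ is unbounded, or contains another point with $s=0$.

*Proof of Theorem 1.2.* Take $K\ge10^4$ as in Proposition 4.1. Let $\Sigma$ consist of $(u_+,0)$ and all solutions of (8.1) with $s>0$ for which $s\Phi$ is admissible.

The set $\Sigma$ is open among the solutions with $s\ge0$. At points with $s>0$, this holds because Proposition 4.1 strictly improves (4.1) and the bounds on $c$ and $\varepsilon$. Near $(u_+,0)$, all solutions lie on the local curve, which is admissible for small $s>0$.

The set $\Sigma$ is also closed. Only limits with $s=0$ need discussion. The lower bound on $s$ in Proposition 4.1 forces $\varepsilon\ge K^{-1}\alpha^{10}$ at such a limit, so $(c,\varepsilon)\in\mathcal R$. Proposition 3.3 and Lemmas 3.2 and 7.4 identify the limit as $(u_+,0)$.

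The component of $(u_+,0)$ therefore lies in $\Sigma$ and has no other point with $s=0$. So it is unbounded.

On $\Sigma\cap\{\varepsilon\ge\varepsilon_0\}$, Proposition 4.1 bounds $s$, $c$, $\varepsilon$ and $\|\Delta\Phi\|$. Since $|\nabla\Psi|\lesssim1$, elliptic regularity then bounds $\Phi$ in $\mathcal X$. Hence $\inf\varepsilon=0$ on the component. By connectedness, $\nu$ takes every value in $(0,\nu_+)$.

Let $\mathcal C$ be this component with $(u_+,0)$ removed. It is connected, because near that point the component is a half-curve. On $\mathcal C$ we have $\ell\sim c\delta^{1/3}\sim\alpha^{3/2}\nu^{1/6}$. The stated estimates are therefore those of Proposition 4.1. ∎

*Proof of Theorem 1.3.* The lower bound is the last assertion of Proposition 4.1. In the stated limit, Lemmas 7.2 and 7.3 give
$$16\sqrt2\,s^2\simeq c\delta D^2\simeq8C_*\,c\delta\,(2cs)^{1/2}.$$
Hence $s\simeq(C_*c/2)^{2/3}\varepsilon^{1/3}$. It remains to insert $c\simeq\frac4{15}\alpha^2$ and $\varepsilon=\nu/\alpha$. ∎
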